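\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Oscr}{\mathcal{O}}
\newcommand{\Ascr}{\mathcal{A}}
\newcommand{\Bscr}{\mathcal{B}}
\newcommand{\Xscr}{\mathcal{X}}
\newcommand{\Yscr}{\mathcal{Y}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\coh}{coh}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Regular Models of Central Simple Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is known that a central simple algebra over a function field need not have a Cayley-Hamilton smooth model, and that over a surface it always has a model of finite global dimension. In this paper we prove resolution of singularities for orders, in the homological sense, in arbitrary dimension. Every order on a complex variety is dominated by a maximal order of finite global dimension, in the same central simple algebra, on a projective modification of the variety. The resolution is terminal, and in each dimension and degree only finitely many formal local types occur. Its center has abelian quotient singularities, and central singularities cannot be avoided: in every dimension $\geq 3$ there is a division algebra of degree five having no order of finite global dimension on any smooth projective model.
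\end{abstract}

\maketitle

\section{Introduction} \label{intro}

Hironaka's theorem provides every function field over $\C$ with a smooth projective model. To ask the same of a central simple algebra over such a field, one must first decide what a smooth order is. The lifting property leads to the Cayley-Hamilton smooth orders of W. Schelter \cite{Schelter} and C. Procesi \cite{Procesi}. Their local structure was determined in \cite{LBlocal} and their central singularities were studied in \cite{BLV}. This class is too small for a desingularization theorem. Over a surface, L. Le Bruyn \cite{LBmodels} proved that such a model exists only if the ramification divisor can be made a disjoint union of smooth curves. The alternative is to ask for finite global dimension. Here the answer is positive over surfaces \cite{CI05}, and in this paper we show that it is positive in every dimension.

All varieties are integral and defined over $\C$. Let $Y$ be a variety of dimension $d$ with function field $K$, and let $\Sigma$ be a central simple $K$-algebra of degree $n$. An {\em order} on $Y$ in $\Sigma$ is a coherent sheaf of $\Oscr_Y$-subalgebras $A \subset \Sigma$ with $KA = \Sigma$. It is {\em maximal} if it lies in no larger order. It is {\em regular} if, for every closed point $y$, the ring $A_y$ has global dimension $d$ and is a maximal Cohen-Macaulay $\Oscr_{Y,y}$-module.

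For a prime divisor $E$ on a normal model of $K$, the residue of the Brauer class of $\Sigma$ defines a cyclic extension of $\C(E)$, see \cite{AM}. Its degree $e_E$ divides $n$ and is called the {\em ramification index}. For a maximal order $A$ on a normal variety $Y$ put
\[
\Delta_A = \sum_{E \subset Y} \Bigl(1 - \frac{1}{e_E}\Bigr) E .
\]
As in \cite{eleven}, $A$ is {\em terminal} if $K_Y + \Delta_A$ is $\Q$-Cartier and $e_E\,\delta(E) > 1$ for every exceptional prime divisor $E$ over $Y$. Here $\delta(E)$ is the log discrepancy of $E$ with respect to $(Y,\Delta_A)$.

The local models of our resolution are the following. Write $S = \C[[y_1,\hdots,y_d]]$.

\begin{definition}
Let $G$ be a finite group of diagonal matrices in $GL_d(\C)$. A projective representation $G \to PGL(V)$ is {\em traceless} if for every $g \neq 1$ the lifts of $g$ to $GL(V)$ have trace zero. In that case we call the $S^G$-order
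\[
A(G,V) = (\End(V) \otimes S)^G
\]
a {\em standard order} of dimension $d$ and degree $n = \dim V$.
\end{definition}

We will see that standard orders are regular and that there are finitely many of them for given $d$ and $n$. If $n$ is prime, a standard order is a matrix ring over $S$, a skew group ring $S * (\Z/n)$, or a completed quantum affine space. Our main theorem is the following.

\begin{theorem} \label{main}
Let $\Lambda$ be an order in $\Sigma$ on a variety $X_0$, and let $U \subset X_0$ be the open set where $X_0$ is smooth and $\Lambda$ is Azumaya. There exist a normal variety $Y$, a projective birational morphism $f : Y \to X_0$ which is an isomorphism over $U$, and an order $A$ on $Y$ in $\Sigma$ containing $f^{-1}\Lambda$, such that
\begin{enumerate}
\item $A$ is maximal and regular;
\item for every closed point $y \in Y$ one has $\hat{\Oscr}_{Y,y} \simeq S^G$ and $\hat{A}_y \simeq A(G,V)$ for some standard order $A(G,V)$;
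\item $A$ is terminal.
\end{enumerate}
In particular, every central simple algebra over a finitely generated extension of $\C$ contains a regular maximal order on a normal projective model of its center.
\end{theorem}

For $\Sigma = K$ the group $G$ is trivial and we recover Hironaka's theorem, which is used in the proof. If $\Lambda$ is itself maximal, then $f_*A = \Lambda$.

For $d \leq 2$ the center $Y$ can be taken smooth \cite{CI05}. Dimension three is where Cayley-Hamilton smooth orders acquire central singularities \cite{BLV}. It is also where regular models are forced to have them.

\begin{theorem} \label{singular}
For every $d \geq 3$ there is a division algebra $\Sigma$ of degree five, with center $K$ finitely generated of transcendence degree $d$ over $\C$, such that no smooth projective model of $K$ carries an order in $\Sigma$ of finite global dimension.
\end{theorem}

Several partial forms of theorem~\ref{main} were known in higher dimensions. In degree two, regular models can be extracted from the standard conic bundles of V. Sarkisov \cite{Sarkisov}, by taking even Clifford algebras. Terminal resolutions were constructed in general in \cite{eleven}, in part by toroidal methods. That result concerns discrepancies and gives no homological control of the order. D. Chan and C. Ingalls \cite{CI26} recently constructed maximal orders of finite global dimension with prescribed toric ramification on affine space, inside a suitable algebra Morita equivalent to the given one.

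The closest earlier result is due to T. De Deyn \cite{DeDeyn}: every order is dominated by an Azumaya algebra on a smooth Deligne-Mumford stack. This is our first step. The direct image of such an algebra on the coarse space is, however, in general neither maximal nor regular. To be Morita equivalent to its direct image, the algebra must see all irreducible twisted representations of all stabilizer groups, and in $\Sigma$ there are only $n$ dimensions available for this. Our contribution is a procedure which shrinks the stabilizers until this happens automatically.

Section~\ref{strategy} describes the procedure and states the two propositions on which it rests. Standard orders are treated in section~\ref{standard}, and the two propositions are proved in sections~\ref{traces} and~\ref{existence}. Section~\ref{central} contains the proof of theorem~\ref{singular} and the final section that of theorem~\ref{main}.

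\section{The strategy} \label{strategy}

Fix $X_0$, $\Lambda$ and $U$ as in theorem~\ref{main}. By a {\em log resolution} we mean a projective birational morphism $X \to X_0$ which is an isomorphism over $U$, such that $X$ is smooth and $D = X - U$ is a simple normal crossing divisor.

Recall from \cite{KKMS} that $(X,D)$ has a finite cone complex $\Phi_X$. It has a cone $\mathbb{R}_{\geq 0}^r$, with lattice $\Z^r$, for every connected component of an intersection of $r$ components of $D$. A primitive lattice point $v$ in one of these cones defines a monomial divisorial valuation of $K$, whose ramification index we denote by $e(v)$. For $m \geq 1$ we call the lattice point $mv$ {\em unramified} if $e(v)$ divides $m$. Thus $nv$ is always unramified.

\begin{definition}
A {\em marked fan} $(\Phi,b)$ consists of a complex $\Phi$ obtained from $\Phi_X$ by finitely many star subdivisions, together with a nonzero lattice point $b_\rho$ on every ray $\rho$ of $\Phi$. A {\em box point} of a cone $\sigma \in \Phi$ is a lattice point
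\[
u = \sum_{\rho \subset \sigma} a_\rho b_\rho \qquad \text{with all } 0 \leq a_\rho < 1 .
\]
The marked fan is {\em admissible} if all $b_\rho$ are unramified. It is {\em reduced} if it is admissible and no nonzero box point of any cone is unramified.
\end{definition}

All cones of $\Phi$ are simplicial. Let $N_\sigma$ be the lattice in the linear span of $\sigma$. The box points of $\sigma$ are representatives for the finite abelian group
\[
G_\sigma = N_\sigma \Big/ \sum_{\rho \subset \sigma} \Z b_\rho .
\]
We write $v_\rho$ for the primitive point of $\rho$. In a reduced marked fan we have $b_\rho = e(v_\rho)v_\rho$, since otherwise $e(v_\rho)v_\rho$ would be an unramified box point of $\rho$.

\medskip
\noindent
{\bf Reduction step.} Let $u \neq 0$ be an unramified box point. Replace $\Phi$ by its star subdivision at $u$, mark the ray through $u$ by $u$, and keep all other markings. If $u$ lies on a ray of $\Phi$, this only changes the marking of that ray.

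\begin{lemma} \label{terminate}
Every sequence of reduction steps is finite. Hence every log resolution carries a reduced marked fan.
\end{lemma}

\begin{proof}
Let $u = \sum_{\rho \subset \tau} a_\rho b_\rho$ lie in the relative interior of the cone $\tau$, so that $0 < a_\rho < 1$. A maximal cone $\sigma$ having $\tau$ as a face is replaced by at most $d$ cones $\sigma_\rho$, one for each ray $\rho$ of $\tau$, in which $u$ takes the place of $b_\rho$. Comparing determinants gives
\[
|G_{\sigma_\rho}| = a_\rho |G_\sigma| < |G_\sigma| .
\]
The other maximal cones do not change. So the positive integer $\sum_\sigma (d+1)^{|G_\sigma|}$, summed over the maximal cones, drops at each step. Reduction preserves admissibility, and we can start from the admissible marked fan $(\Phi_X, nv_\rho)$.
\end{proof}

For example, let $X = \Spec \C[x,y,z^{\pm 1}]$, let $D = \{xy=0\}$ and let $\Sigma$ be the symbol algebra $(z,xy^2)_5$. The complex $\Phi_X$ is a quadrant, and $(i,j)$ is unramified if and only if $5$ divides $i+2j$. Reducing at $(1,2)$ and then at $(3,1)$ gives the reduced marked fan with markings
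\[
(5,0), \quad (3,1), \quad (1,2), \quad (0,5).
\]
The group of order $25$ has been replaced by three groups of order $5$. The middle cone creates a curve of cyclic quotient singularities of type $\frac{1}{5}(1,2)$.

\medskip
Next we recall the geometry attached to a marked fan. The subdivision $\Phi$ defines a normal toroidal variety $Y$ and a projective birational morphism $Y \to X$ which is an isomorphism over $U$, see \cite{KKMS}. The strata of $Y$ correspond to the cones of $\Phi$, and $B = Y - U$ has one component $B_\rho$ for each ray. Write $b_\rho = m_\rho v_\rho$. The {\em orbifold} $\Yscr = \Yscr(\Phi,b)$ is obtained from the canonical smooth stack of $Y$ by extracting an $m_\rho$-th root of each $B_\rho$. It is a smooth separated Deligne-Mumford stack with coarse space $p : \Yscr \to Y$, and $p$ is an isomorphism over $U$. We write $\Bscr_\rho$ for the reduced preimage of $B_\rho$.

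\'Etale locally on $X$, the orbifold $\Yscr$ is a pull-back of the toric stack of a stacky fan \cite{BCS,FMN}. This gives the following standard properties.

\begin{itemize}
\item[(O1)] Let $y$ be a closed point of the open stratum of a cone $\sigma$ with markings $b_1,\hdots,b_r$. \'Etale locally near $y$, the stack $\Yscr$ is $[\mathbb{A}^d/G_\sigma]$. The class of $\sum a_i b_i$ acts by
\[
\mathrm{diag}(e^{2\pi \sqrt{-1} a_1},\hdots,e^{2 \pi \sqrt{-1} a_r},1,\hdots,1),
\]
and the $\Bscr_\rho$ through $y$ are the first $r$ coordinate hyperplanes. In particular $G_\rho$ is a subgroup of the stabilizer of every point of $\Bscr_\rho$.
\item[(O2)] Suppose that $\Phi'$ equals or subdivides $\Phi$, and that every marking of $(\Phi',b')$ is a nonnegative integral combination of the markings of a cone of $(\Phi,b)$ containing it. Then the identity of $U$ extends to a proper morphism $\Yscr(\Phi',b') \to \Yscr(\Phi,b)$. On stabilizers it is given by the inclusions of lattices $N_{\sigma'} \subset N_\sigma$.
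\item[(O3)] The morphism $\Yscr(\Phi,nb) \to \Yscr(\Phi,b)$ extracts an $n$-th root of each $\Bscr_\rho$. Likewise $\Yscr(\Phi_X,nv_\rho) \to X$ extracts an $n$-th root of each component of $D$.
\end{itemize}

The morphism in (O2) is given by monomials in the charts of (O1). These local morphisms glue, because an extension of the identity of $U$ is unique up to unique isomorphism \cite[Appendix A]{FMN}.

\begin{definition}
An {\em Azumaya model} of $\Lambda$ on $\Yscr$ is an Azumaya algebra $\Ascr$ on $\Yscr$ together with an identification $\Ascr|_U = \Lambda|_U$, such that the order $p_*\Ascr \subset \Sigma$ contains the local sections of $\Lambda$.
\end{definition}

The two conditions in the definition of a reduced marked fan have opposite purposes. Admissibility makes the stabilizers large enough to absorb the ramification. This gives the following result, proved in section~\ref{existence}.

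\begin{proposition} \label{exists}
The log resolution $X$ can be chosen so that $\Lambda$ has an Azumaya model on the orbifold of every admissible marked fan.
\end{proposition}

The absence of unramified box points makes the stabilizers small. We prove this in section~\ref{traces}, in the following form.

\begin{proposition} \label{vanish}
Let $\Ascr$ be an Azumaya model on the orbifold of a reduced marked fan, and let $y$ be a closed point. Then every nontrivial element of the stabilizer of $y$ has trace zero on the fiber $\Ascr(y) \simeq M_n(\C)$.
\end{proposition}

The order $A$ of theorem~\ref{main} will be $p_*\Ascr$. Subdivision at box points is the classical way to resolve toric singularities \cite{KKMS}, and it also underlies the destackification algorithm of D. Bergh \cite{Bergh}. The difference here is that the Brauer class decides which box points may be used, and that neither the stabilizers nor the singularities of $Y$ are meant to disappear.

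\section{Standard orders} \label{standard}

Let $G \subset GL_d(\C)$ be a finite diagonal group and $V$ a projective representation of dimension $n$. A choice of lifts $\tilde{g} \in GL(V)$ gives a $2$-cocycle $c$ with values in $\C^*$, and makes $V$ a module over the twisted group algebra $\C_cG$. The trace of $g$ on $\End(V)$ is
\[
tr(\tilde{g})\, tr(\tilde{g}^{-1}) = |tr(\tilde{g})|^2/|\det \tilde{g}|^{2/n} .
\]
Hence $V$ is traceless if and only if every $g \neq 1$ has trace zero on $\End(V)$.

\begin{lemma} \label{regular}
Let $V$ be traceless and let $T = S *_c G$ be the twisted skew group ring. Then
\[
M_{|G|}(A(G,V)) \simeq M_n(T^{op}) .
\]
The ring $A(G,V)$ has global dimension $d$ and is a maximal Cohen-Macaulay $S^G$-module. Moreover $|G|$ divides $n^2$, and for given $d$ and $n$ there are only finitely many standard orders up to isomorphism.
\end{lemma}

\begin{proof}
The $\C_cG$-modules $V^{\oplus |G|}$ and $(\C_cG)^{\oplus n}$ both have trace $n|G|$ at $1$ and trace zero at the other elements of $G$. As $\C_cG$ is semisimple, they are isomorphic. Put $P = T \otimes_{\C_cG} V = S \otimes V$. Then $P^{\oplus |G|} \simeq T^{\oplus n}$ and
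\[
\End_T(P) = \End_S(P)^G = A(G,V),
\]
which proves the first claim. Since $|G|$ is invertible, a $T$-module has the same projective dimension over $T$ as over $S$. So $T$ has global dimension $d$, and so does $A(G,V)$. As an $S^G$-module, $A(G,V)$ is a direct summand of $S^{\oplus n^2}$, hence maximal Cohen-Macaulay.

Averaging traces gives $\dim \End(V)^G = n^2/|G|$, so $|G|$ divides $n^2$. This leaves finitely many diagonal groups $G$. For each of them $H^2(G,\C^*)$ is finite, and $V$ is determined by $c$ and $n$.
\end{proof}

Two extreme cases are worth recording. If $G$ is cyclic of order $n$, then $c$ can be taken trivial and $V$ is the regular representation. So $A(G,V) \simeq S * G$.

If $|G| = n^2$, then $V$ is irreducible and every character of $G$ occurs exactly once in $\End(V)$, with an invertible eigenvector. Let $\xi_i$ be the eigenvector for which $x_i = \xi_i \otimes y_i$ is invariant. The monomials in the $x_i$ form a topological basis of $A(G,V)$, so
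\[
A(G,V) \simeq \C\langle\langle x_1,\hdots,x_d \rangle\rangle/(x_ix_j - q_{ij}x_jx_i) \qquad \text{with } q_{ij}^n = 1 .
\]
For prime $n$ the only remaining case is $G = 1$. This gives the list announced in the introduction.

\begin{lemma} \label{linear}
Let $\Omega$ be an Azumaya $S$-algebra with an action of $G$ extending the action on $S$. Then $\Omega \simeq \End(V) \otimes S$ equivariantly, for a projective representation $V$ of $G$.
\end{lemma}

\begin{proof}
Let $\mathfrak{m}$ be the maximal ideal of $S$ and write $\Omega = \End_S(P)$ with $P$ free. Each $g$ acts as conjugation by a $g$-semilinear automorphism of $P$. These automorphisms give a $2$-cocycle with values in $S^* = \C^* \times (1+\mathfrak{m})$. As $1+\mathfrak{m}$ is uniquely divisible, we can rescale them so that the cocycle $c$ has values in $\C^*$. Then $P \to V = P/\mathfrak{m}P$ is a surjection of $\C_cG$-modules. A $\C_cG$-linear section induces an equivariant isomorphism $S \otimes V \simeq P$.
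\end{proof}

\section{Vanishing of traces} \label{traces}

In this section we prove proposition~\ref{vanish}. The character of a projective representation vanishes at any element whose lift is conjugate to a different lift. We use a geometric form of this classical fact, in which Galois conjugation over the function field of a divisor plays the role of conjugation in the group. The same mechanism is behind the inner local systems of Y. Ruan \cite{Ruan} and the balanced representations in the work of A. Kresch and Y. Tschinkel \cite{KT}.

Recall the structure of a hereditary order $H$ over a discrete valuation ring with residue field $\kappa$ of characteristic zero, see \cite[\S 39]{Reiner} and \cite{AM}. The center of each simple factor of $H/\rad H$ is the cyclic extension of $\kappa$ defined by the residue of the Brauer class. Further, $H$ is maximal if and only if $H/\rad H$ is simple.

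\begin{lemma} \label{divisor}
Let $\Ascr$ be an Azumaya model on the orbifold of any marked fan. Let $\rho$ be a ray with primitive point $v$ and marking $Nv$.
\begin{enumerate}
\item If $N = e(v)$, then $p_*\Ascr$ is a maximal order at the generic point of $B_\rho$.
\item If the class of $mv$ in $G_\rho$ has nonzero trace on the fiber of $\Ascr$ at some closed point of $\Bscr_\rho$, then $e(v)$ divides $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $O$ be the local ring of $Y$ along $B_\rho$, with uniformizer $t$ and residue field $\kappa$. Over $O$ the orbifold is $[\Spec O'/G]$, where $O' = O[s]/(s^N-t)$. The group $G = G_\rho$ is cyclic of order $N$, and its generator $v$ multiplies $s$ by a primitive $N$-th root of unity. The algebra $\Ascr$ corresponds to an Azumaya $O'$-algebra $\Omega$ with $G$-action, and the stalk of $p_*\Ascr$ is $H = \Omega^G$.

The skew group ring $\Omega * G$ is hereditary and Noetherian. We have $H \simeq \epsilon (\Omega * G) \epsilon$ for the averaging idempotent $\epsilon$, so $H$ is hereditary as well \cite{Sandomierski}.

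The group $G$ acts $\kappa$-linearly on the central simple $\kappa$-algebra $\bar{\Omega} = \Omega/s\Omega$. By the Skolem-Noether theorem, $v$ acts as conjugation by a unit $z$ with $z^N = a \in \kappa^*$. As $\kappa$ contains $\C$, the algebra $\kappa[z]$ is a product of copies of the field $\kappa(a^{1/N})$. Its centralizer $\bar{\Omega}^G$ is therefore semisimple with center $\kappa[z]$.

The kernel $(s\Omega)^G$ of the surjection $H \to \bar{\Omega}^G$ has its $N$-th power in $tH$. Hence $H/\rad H = \bar{\Omega}^G$, and the structure theory gives
\begin{equation} \label{index}
e(v) = [\kappa(a^{1/N}):\kappa] = \text{the order of $a$ in } \kappa^*/\kappa^{*N} .
\end{equation}

(1) If $N = e(v)$, then $\kappa[z]$ has dimension at most $N$ and is a product of fields of degree $N$. So it is a field, $H/\rad H$ is simple and $H$ is maximal.

(2) The restriction of $\Ascr$ to the connected stack $\Bscr_\rho$ splits into eigenbundles for $G_\rho$, and these have constant rank. So $mv$ also has nonzero trace on $\bar{\Omega}$. This trace equals $\Trd(z^m)\Trd(z^{-m})$, whence $\Trd(z^m) \neq 0$.

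Fix $\lambda \in \bar{\kappa}$ with $\lambda^N = a$. Every eigenvalue of $z$ is $\lambda$ times a root of unity, so $\Trd(z^m) \in \lambda^m \C^*$. Since $\Trd(z^m)$ lies in $\kappa$, we get $\lambda^m \in \kappa$ and $a^m \in \kappa^{*N}$. By \eqref{index}, $e(v)$ divides $m$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{vanish}]
Let $y$ lie in the open stratum of $\sigma$. Suppose that a nontrivial $g \in G_\sigma$ has nonzero trace on $\Ascr(y)$. Represent $g$ by a box point $u \neq 0$, and let $\tau$ be the face of $\sigma$ containing $u$ in its relative interior. Choose $M \geq 1$ such that $Mu$ is an integral combination of the markings of $\tau$.

Let $(\Phi',b')$ be the star subdivision at $u$, where the ray $\rho'$ through $u$ is marked by $Mu$ and the other markings are kept. By (O2) there is a proper morphism
\[
h : \Yscr(\Phi',b') \to \Yscr(\Phi,b),
\]
and $h^*\Ascr$ is an Azumaya model. The divisor $\Bscr_{\rho'}$ maps onto the closed stratum of $\tau$, which contains $y$. Choose a closed point $y' \in \Bscr_{\rho'}$ over $y$.

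The class of $u$ in $G_{\rho'}$ belongs to the stabilizer of $y'$, and $h$ maps it to $g$. Its trace on $(h^*\Ascr)(y') = \Ascr(y)$ is therefore nonzero. By lemma~\ref{divisor}(2) the box point $u$ is unramified. This contradicts the assumption that $(\Phi,b)$ is reduced.
\end{proof}

\section{Existence of Azumaya models} \label{existence}

In this section we prove proposition~\ref{exists}. We use twisted sheaves as in \cite{Lieblich}. Given $\gamma \in H^2(\Yscr,\Gm)$, we fix a gerbe representing it, and a {\em $\gamma$-twisted sheaf} is a sheaf of weight one on this gerbe. The Azumaya algebras of class $\gamma$ are the algebras $\End(F)$ with $F$ a locally free $\gamma$-twisted sheaf of positive rank. A coherent twisted sheaf on $U$ extends to a coherent twisted subsheaf of its direct image on $\Yscr$.

Let $\alpha \in H^2(U,\Gm)$ be the class of $\Lambda|_U$. The first lemma is the well-known fact that root stacks absorb ramification, compare \cite{KT,DeDeyn}.

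\begin{lemma} \label{extend}
If $(\Phi,b)$ is admissible, then $\alpha$ extends uniquely to a class in $H^2(\Yscr,\Gm)$, where $\Yscr = \Yscr(\Phi,b)$.
\end{lemma}

\begin{proof}
If a class $\gamma$ is trivial on $U$, there is a $\gamma$-twisted line bundle on $U$. The double dual of a coherent extension is reflexive of rank one on a smooth stack, hence a twisted line bundle. So $\gamma$ is trivial, which proves uniqueness.

For existence, lift $\alpha$ to the class $\beta \in H^2(U,\mu_n)$ of the $PGL_n$-torsor of $\Lambda|_U$. Let $Y^\circ$ be the complement in $Y$ of the closed strata of codimension $\geq 2$, and use the same superscript for the parts of $\Yscr$, $B_\rho$ and $\Bscr_\rho$ over $Y^\circ$. Cohomological purity \cite[VI.5]{Milne} is \'etale local, so it holds on smooth Deligne-Mumford stacks. It gives $H^2(\Yscr,\mu_n) = H^2(\Yscr^\circ,\mu_n)$ and an exact sequence
\[
H^2(\Yscr^\circ,\mu_n) \longrightarrow H^2(U,\mu_n) \longrightarrow \bigoplus_\rho H^1(\Bscr_\rho^\circ,\Z/n) .
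\]
The divisor $B^\circ_\rho$ pulls back to $m_\rho \Bscr^\circ_\rho$. Hence the residue of $\beta$ along $\Bscr_\rho^\circ$ is $m_\rho$ times the pull-back of its residue along $B_\rho^\circ$. The latter lies in $H^1(B_\rho^\circ,\Z/n)$, which injects into $H^1(\C(B_\rho),\Z/n)$, so it has order $e(v_\rho)$. As $e(v_\rho)$ divides $m_\rho$, all residues on $\Yscr^\circ$ vanish and $\beta$ extends.
\end{proof}

The next lemma is a variant of \cite[Theorem 1.1]{DeDeyn}, and the idea of flattening a module on a root stack is the one used there. We include a proof because we need the resulting stack to be a root stack over a log resolution.

\begin{lemma} \label{root}
The log resolution $X$ can be chosen so that $\Lambda$ has an Azumaya model on $\Xscr = \Yscr(\Phi_X,nv_\rho)$.
\end{lemma}

\begin{proof}
Start with any log resolution $X$. By lemma~\ref{extend}, $\alpha$ extends to a class $\gamma$ on $\Xscr$. Write $\Lambda|_U = \End(F_U)$ with $F_U$ twisted of rank $n$. Let $j : U \to \Xscr$ be the inclusion and choose a coherent twisted subsheaf $F_0 \subset j_*F_U$ extending $F_U$. Then $F = \Lambda F_0 \subset j_*F_U$ is again a coherent extension of $F_U$, and $\Lambda$ acts on it.

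Let $I$ be the $n$-th Fitting ideal of $F$. Fitting ideals are unaffected by twisting, so $I$ is an ideal sheaf on $\Xscr$. It is trivial on $U$. Let $J \subset \Oscr_X$ be the direct image of $I^n$. Locally on $X$ we have $\Xscr = [\Spec R/\mu_n^r]$, and $I$ is generated by eigenvectors $h_1,\hdots,h_l \in R$. The $h_i^n$ are invariant, so
\begin{equation} \label{ideals}
(h_1^n,\hdots,h_l^n) \subset JR \subset I^n .
\end{equation}

By Hironaka's theorem there is a log resolution $X'$ dominating $X$ on which $J$ becomes invertible. Let $\Xscr'$ be the corresponding root stack. Every component of $D$ pulls back to $n$ times an effective Cartier divisor on $\Xscr'$. So there is a morphism $\Xscr' \to \Xscr$ extending the identity of $U$.

We claim that $I$ becomes invertible on $\Xscr'$. Let $R'$ be a strictly Henselian local ring of $\Xscr'$ and write $JR' = \varphi R'$. If $h$ is a monomial of degree $n$ in the $h_i$, then $h^n \in \varphi^n R'$ by \eqref{ideals}. As $R'$ is normal, $h \in \varphi R'$. Thus $I^nR' = \varphi R'$, and the claim follows.

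Fitting ideals commute with base change. If a finite module of rank $n$ over a local domain has invertible $n$-th Fitting ideal, then it is free modulo torsion \cite[Lemma 1]{Lipman}. Hence the pull-back of $F$ to $\Xscr'$, taken modulo torsion, is a locally free twisted sheaf $F'$. It extends $F_U$ and $\Lambda$ acts on it. So $\End(F')$ is an Azumaya model, and we replace $X$ by $X'$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{exists}]
Choose $X$ as in lemma~\ref{root}, and let $(\Phi,b)$ be admissible. Put $\Yscr = \Yscr(\Phi,b)$ and $\Yscr' = \Yscr(\Phi,nb)$. All markings of $\Yscr'$ are divisible by $n$, so (O2) gives morphisms
\[
\Xscr \longleftarrow \Yscr' \stackrel{\pi}{\longrightarrow} \Yscr .
\]
Pulling back from $\Xscr$ we obtain an Azumaya model $\Ascr'$ on $\Yscr'$. Let $\gamma$ be the extension of $\alpha$ to $\Yscr$. By the uniqueness in lemma~\ref{extend}, the class of $\Ascr'$ is $\pi^*\gamma$. So $\Ascr' = \End(F')$ for a locally free $\pi^*\gamma$-twisted sheaf $F'$ of rank $n$, on which $\Lambda$ acts.

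The direct image $F = \pi_*F'$ is a $\gamma$-twisted sheaf on $\Yscr$. It agrees with $F'$ over $U$ and $\Lambda$ acts on it. It remains to see that $F$ is locally free.

\'Etale locally on $\Yscr$ the gerbe is trivial, and by (O3) the morphism $\pi$ has the form $[\Spec R'/\mu_n^r] \to \Spec R$ with $R'$ finite and free over $R$. There $F'$ is a finite projective $R'$-module, hence a finite projective $R$-module. Its module of invariants $F$ is a direct summand, so it is projective over $R$. Therefore $\End(F)$ is an Azumaya model on $\Yscr$.
\end{proof}

\section{Central singularities} \label{central}

In this section we prove theorem~\ref{singular}. The example is modelled on S. Abhyankar's counterexample to simultaneous resolution \cite{AbhSim}. A related phenomenon was found by Chan and Ingalls \cite{CI21}, who showed that terminal Brauer classes on arithmetic surfaces can live on singular centers. We begin with a local obstruction. The depth argument in its proof is that of M. Ramras \cite{Ramras}.

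\begin{lemma} \label{obstruction}
Let $\kappa \supset \C$ be a field and let $h \in \kappa^*$ not be a fifth power. Let $R = \kappa[[x,y]]$, with fraction field $L$, and let $a,b$ be integers prime to $5$. Then $\Sigma = (h,x^ay^b)_5$ is a division algebra over $L$, and no $R$-order in $\Sigma$ has finite global dimension.
\end{lemma}

\begin{proof}
Write $\Sigma = \bigoplus_{i=0}^4 L(h^{1/5}) j^i$ with $j^5 = x^ay^b$. Let $w$ be a valuation of $L$, trivial on $\kappa$, with value group $\Gamma$. Assume that $h$ is not a fifth power in the residue field and that $w(x^ay^b) \notin 5\Gamma$. Then $w$ extends uniquely to $L(h^{1/5})$, with the same value group. The formula
\[
w\Bigl(\sum_i c_i j^i\Bigr) = \min_i \Bigl( w(c_i) + \tfrac{i}{5}\, w(x^ay^b) \Bigr)
\]
defines a valuation of $\Sigma$, because the nonzero terms have distinct values. So $\Sigma$ is a division algebra. Its value group is $\Gamma + \frac{1}{5}\Z\, w(x^ay^b)$, and $w(\Nrd u) = 5w(u)$ for all $u \neq 0$, see \cite[Chapter 1]{TW}.

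Apply this first to a monomial valuation for which $w(x)$ and $w(y)$ are rationally independent. Since $(1,0) \notin 5\Z^2 + \Z(a,b)$, we find that
\begin{equation} \label{norm}
\text{no element of $xR^*$ is a reduced norm from $\Sigma$.}
\end{equation}
Apply it next to the $x$-adic valuation. Its extension to $\Sigma$ has value group $\frac{1}{5}\Z$. The valuation ring $O$ of the extension is the unique maximal $R_{(x)}$-order. Let $\mathfrak{P}$ be its maximal ideal.

Now suppose that $A$ is an $R$-order of finite global dimension. As $R$ is complete and $A$ has no nontrivial idempotents, $A$ is local. We claim that a finitely generated left $A$-module $M$ which is free over $R$ is free over $A$.

The depth of $A$ over $R$ is $1$ or $2$. Divide out by $x$ in the first case and by $x,y$ in the second. This sequence is regular on both $A$ and $M$. So the finite minimal free resolution of $M$ reduces to a minimal free resolution, of the same length, over a ring $\bar{A}$ of depth zero. Such a ring contains an element $c \neq 0$ with $c \cdot \rad \bar{A} = 0$. Hence no map from a nonzero free left $\bar{A}$-module given by a matrix over $\rad \bar{A}$ is injective. The resolution must have length zero, which proves the claim.

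Let $M$ be a maximal order containing $A$ and put $I = M \cap \mathfrak{P}$. Both are reflexive, hence free, over $R$. By the claim $M = Az$ and $I = Az'$ for some $z,z' \in \Sigma^*$. So $I = Mu$ with $u = z^{-1}z'$.

At a height one prime $\mathfrak{q} \neq (x)$ we have $I_{\mathfrak{q}} = M_{\mathfrak{q}}$, so $\Nrd u$ is a unit at $\mathfrak{q}$. At $(x)$ we have $\mathfrak{P} = Ou$, so $\Nrd u$ has $x$-adic value $1$. Thus $\Nrd u \in xR^*$, contradicting \eqref{norm}.
\end{proof}

\begin{proof}[Proof of theorem~\ref{singular}]
Let $C$ be an elliptic curve and $t \in \C(C)$ a local parameter at the origin $o$. Put $X = C^d$ and $K = \C(X)$. Let $x_0$, $y_0$ and $h$ be the pull-backs of $t$ from the first three factors, and define
\[
\Sigma = (h, x_0y_0^2)_5 .
\]
Let $R_0$ be the local ring of $X$ along $\{o\} \times \{o\} \times C^{d-2}$. It is regular of dimension two with parameters $x_0,y_0$. It has the coefficient field $\kappa = \C(C^{d-2})$, in which $h$ is not a fifth power. By lemma~\ref{obstruction}, $\Sigma$ is a division algebra.

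Let $\theta = (1+\sqrt{5})/2$. Let $\nu$ be the restriction to $K$ of the monomial valuation of $\kappa[[x_0,y_0]]$ with $\nu(x_0) = \theta$ and $\nu(y_0) = 1$. Its residue field is $\kappa$. Put
\[
x_{i+1} = y_i, \qquad y_{i+1} = x_i/y_i, \qquad R_{i+1} = R_i[y_{i+1}]_{(x_{i+1},y_{i+1})} .
\]
Because $\theta - 1 = 1/\theta$, we have $\nu(x_i) = \theta\,\nu(y_i) > 0$ for all $i$. So the $R_i$ are the successive quadratic transforms of $R_0$ along $\nu$, and $\hat{R}_i = \kappa[[x_i,y_i]]$.

Write $x_0y_0^2 = x_i^{a_i}y_i^{b_i}$. Then $(a_0,b_0) = (1,2)$ and $(a_{i+1},b_{i+1}) = (a_i+b_i,a_i)$. By induction
\[
b_i \equiv 2a_i \not\equiv 0 \pmod 5
\]
for all $i$. Thus lemma~\ref{obstruction} applies over every $\hat{R}_i$.

Let $Y$ be a smooth projective model of $K$. Since $X$ is an abelian variety, the birational map $Y \dashrightarrow X$ is a morphism. Let $R$ be the local ring of $Y$ at the center of $\nu$. It dominates $R_0$ and is dominated by $\nu$. So its residue field is $\kappa$ and its dimension is two.

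A two-dimensional regular local ring birationally dominating another one is an iterated quadratic transform of it \cite[Theorem 3]{AbhVal}. Hence $R = R_i$ for some $i$. An order of finite global dimension on $Y$ would give, after localization and completion, an order of finite global dimension over $\hat{R}_i$. Lemma~\ref{obstruction} excludes this.
\end{proof}

\section{The main result} \label{final}

\begin{proof}[Proof of theorem~\ref{main}]
Choose the log resolution $X$ as in proposition~\ref{exists} and a reduced marked fan $(\Phi,b)$ on it as in lemma~\ref{terminate}. Let $p : \Yscr \to Y$ be its orbifold, let $\Ascr$ be an Azumaya model on $\Yscr$, and put $A = p_*\Ascr$. The morphism $f : Y \to X_0$ is projective and is an isomorphism over $U$. By construction $A$ is an order in $\Sigma$ containing $f^{-1}\Lambda$.

\medskip
\noindent
{\bf Local structure.} Let $y$ be a closed point of $Y$ with stabilizer $G$. By (O1) and lemma~\ref{linear} we have $\hat{\Oscr}_{Y,y} = S^G$ and $\hat{A}_y \simeq (\End(V) \otimes S)^G$, where $\End(V) = \Ascr(y)$. By proposition~\ref{vanish}, $V$ is traceless. This proves (2). The global dimension and the depth of $A_y$ are those of its completion, so $A$ is regular by lemma~\ref{regular}.

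\medskip
\noindent
{\bf Maximality.} The sheaf $A$ is maximal Cohen-Macaulay on a normal variety, hence reflexive. By \cite[Theorem 1.5]{AG} it suffices to check maximality in codimension one. On $U$ the order is Azumaya. Along $B_\rho$ it is maximal by lemma~\ref{divisor}(1), since $b_\rho = e(v_\rho)v_\rho$. This completes the proof of (1).

\medskip
\noindent
{\bf Terminality.} The variety $Y$ is $\Q$-factorial and $\Delta_A = B - \sum_\rho B_\rho/e(v_\rho)$. For an exceptional prime divisor $E$ over $Y$, let $\delta_0(E)$ be its log discrepancy with respect to $(Y,B)$. Then
\[
\delta(E) = \delta_0(E) + \sum_\rho \frac{\ord_E(B_\rho)}{e(v_\rho)} .
\]
The divisor $K_Y+B$ is the pull-back of $K_X+D$. So $\delta_0(E)$ is a nonnegative integer, and it is zero exactly when $E$ is the monomial valuation of a primitive lattice point.

If the center of $E$ meets $U$, then $\delta(E) \geq 2$ because $U$ is smooth. If the center lies in $B$ and $E$ is not monomial, then $\delta(E) > \delta_0(E) \geq 1$.

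Finally, let $E$ correspond to a primitive point $v$. As $E$ is exceptional, $v$ lies in the relative interior of a cone $\sigma$ of dimension at least two. Write $e(v)v = \sum_{\rho \subset \sigma} a_\rho b_\rho$ with all $a_\rho > 0$. Since $v = \sum_\rho \ord_E(B_\rho)\,v_\rho$, we have $e(v)\delta(E) = \sum a_\rho$. If this sum were at most $1$, then all $a_\rho < 1$, and $e(v)v$ would be an unramified box point. The marked fan is reduced, so $e(v)\delta(E) > 1$. This proves (3).

\medskip
For the last statement of the theorem, let $X_0$ be any projective model of the center. Take for $\Lambda$ the left order of a coherent subsheaf of $\Sigma$ which spans $\Sigma$ over $K$.
\end{proof}

The resolution is also smooth in the categorical sense. For tame orders of global dimension two on surfaces, the analogue of the next statement is proved in \cite{FIOS}.

\begin{corollary}
If $X_0$ is projective, then for the order $A$ constructed above, $D^b(\coh A)$ is an admissible subcategory of the derived category of a smooth projective variety.
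\end{corollary}

\begin{proof}
The functor $p_* : \coh \Ascr \to \coh A$ has a left adjoint. Whether the unit and counit are isomorphisms can be checked after completing at the closed points of $Y$. There, with $P = S \otimes V$, the equivariant $\End_S(P)$-modules are the $P \otimes_S N$ with $N$ a module over $T' = S *_{c^{-1}} G$. The functor $p_*$ becomes $N \mapsto \mathrm{Hom}_{T'}(S \otimes V^*,N)$. As $V^*$ is traceless, $S \otimes V^*$ is a progenerator by the proof of lemma~\ref{regular}. So $p_*$ is an equivalence.

Now $\coh \Ascr$ is a direct factor of the category of coherent sheaves on the $\mu_n$-gerbe of $\Ascr$. This gerbe is a smooth proper Deligne-Mumford stack over $\C$. By \cite{BLS}, the derived category of any such stack is an admissible subcategory of that of a smooth projective variety.
\end{proof}

\end{document}
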